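\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\arm}{\mathbf{A}}
\newcommand{\harm}{\widehat{\mathbf{A}}}
\newcommand{\Piv}{\mathbf{Piv}}
\newcommand{\Sh}{\mathbf{Sh}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}

\title{Coexisting unbounded clusters and sharp noise sensitivity\\ for Voronoi percolation with moving points}
\author{Claude}
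\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study critical planar Voronoi percolation when the centers of the cells move independently and keep their colors. For every non-deterministic L\'evy motion, we find the time at which crossing events decorrelate. It is the time conjectured by Vanneuville if and only if the motion has bounded variation. For Brownian motion and a box of size $n$, it is $n^{-3/2}$ instead of $n^{-3/4}$.

We prove corresponding correlation bounds for all alternating arm events. Together with recent results on the static model, they give the Hausdorff dimension of the set of times with at least $m$ unbounded clusters, for every $m$. For Brownian motion the dimensions are $67/72$, $5/6$ and $1/6$ for $m=1,2,3$. In particular there are times with two unbounded black clusters, which never happens in dynamical Bernoulli percolation on the triangular lattice. Under sufficiently rough fractional Brownian motions, arbitrarily many unbounded clusters coexist.
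\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Models and main results}

Let $\omega$ be a Poisson process of intensity $1$ in the plane whose points are colored black or white by independent fair coins. Give each closed Voronoi cell the color of its center. This is \textbf{critical Voronoi percolation} \cite{BR}. A \textbf{cluster} is a connected component of the union of the black cells, or of the union of the white cells. Almost surely, all clusters are bounded.

We now let the centers move. Throughout the paper, $X$ is a planar process started from $0$ which is either a \textbf{non-deterministic L\'evy process} or a \textbf{fractional Brownian motion}. Each point of $\omega$ is displaced by its own independent copy of $X$ and keeps its color. We write $\omega(t)$ for the configuration at time $t$. Since $X$ has stationary increments, $(\omega(t))_{t\ge0}$ is stationary. We are interested in the sets of \textbf{exceptional times}
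\[
\cT_m=\{t\ge 0:\ \omega(t)\text{ has at least $m$ unbounded clusters}\}.
\]

\begin{thm}\label{t.BM}
Let $X$ be a planar Brownian motion. Almost surely, $\cT_1$, $\cT_2$ and $\cT_3$ have Hausdorff dimensions $67/72$, $5/6$ and $1/6$, and $\cT_4$ is empty. In particular, there are times at which there are two unbounded black clusters.
\end{thm}

For the usual dynamical percolation on the triangular lattice, where colors are resampled independently, the first two dimensions are $31/36$ \cite{GPS10} and $2/3$ \cite{TV}. Moreover, there is no time with two unbounded black clusters \cite{SS}. So Brownian motion of the centers gives a different dynamical behavior, both qualitatively and at the level of exponents.

In general, the behavior is governed by the quantities
\[
\eps(t)=\E\big[1\wedge|X_t|\big],\qquad H=\limsup_{t\downarrow0}\frac{\log \eps(t)}{\log t}.
\]
We have $H=1/2$ for Brownian motion, and $H=1/\max(\alpha,1)$ for the isotropic $\alpha$-stable process. For fractional Brownian motion, $H$ is the Hurst index.

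\begin{thm}\label{t.dim}
Let
\[
d_1=1-\frac{5H}{36},\qquad d_m=1-\frac{(2m-3)(2m-1)H}{9}\quad(m\ge2).
\]
If $d_m\ge0$, then a.s.\ $\cT_m$ has Hausdorff dimension $d_m$. If $d_m<0$, then a.s.\ $\cT_m$ is empty.
\end{thm}

Thus, for the isotropic $\alpha$-stable motion, two unbounded black clusters appear if $\alpha>5/3$ and do not if $\alpha<5/3$. For any $m$, there are times with $m$ unbounded clusters under a fractional Brownian motion of small enough index. We do not decide whether $\cT_m$ is empty when $d_m=0$.

These two theorems use the values of the static arm exponents, which rest on the recent preprints \cite{O1,O2,O3}; see \eqref{e.exp}. Apart from their two proofs, no proof in this paper depends on those preprints.

\subsection{Previous results on planar Voronoi percolation}

The box-crossing property is due to Tassion \cite{Tas}, and its quenched version to Ahlberg, Griffiths, Morris and Tassion \cite{AGMT}. Vanneuville developed the theory of arm events in \cite{V1,V2}. Cardy's formula was recently proved in \cite{O3}, and its consequences for the scaling limit and for pivotal points are derived in \cite{O1,O2}.

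Dynamical percolation was introduced in \cite{HPS}, and continuum percolation with moving points in \cite{BMW}. The closest work to ours is \cite{V3}. There, Vanneuville proves that $\cT_1\neq\emptyset$ for L\'evy motions with very heavy tails, including $\alpha$-stable motions with $\alpha$ small. He follows the approach of \cite{GV} to long-range exclusion dynamics, and conjectures that the restriction on the tails is not needed. He also studies the \textbf{frozen dynamics}, in which the tiling is fixed and the colors are resampled at rate $1$. His estimates on the frozen dynamics are an essential input for us.

\subsection{Noise sensitivity for moving points}

Let $g_n$ be the indicator of a left-right black crossing of $[0,n]^2$. Let $\arm_j(r,R)$ be the event that $j$ paths of alternating colors cross the annulus $[-R,R]^2\setminus(-r,r)^2$. \textbf{In this paper, $j$ is always $1$ or even}; when $j=1$ the path is black. Let $\alpha_j(r,R)$ be the annealed probability of this event, let $\alpha_j(R)=\alpha_j(1,R)$, and put
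\[
N(r)=r^2\alpha_4(r),\qquad \ell(u)=\min\{r\in\{1,2,\dots\}: uN(r)\ge1\}.
\]
The expected number of pivotal cells for $g_n$ is of order $N(n)$ \cite{V1}.

Noise sensitivity, in the sense of \cite{BKS}, was proved for the frozen dynamics in \cite{AGMT} and for relocation of the points in \cite{AB}. The sharp threshold $t\asymp1/N(n)$ is known for the frozen dynamics \cite[Theorem 1.7]{V3} and for the birth and death dynamics \cite{BPY}. Vanneuville conjectured the same threshold for L\'evy motions. The correct statement is the following.

\begin{thm}\label{t.NS}
Let $t_n\in(0,1]$.
\begin{itemize}
\item[i)] If $\eps(t_n)N(n)\to\infty$, then $\Cov\big(g_n(\omega(0)),g_n(\omega(t_n))\big)\to0$.
\item[ii)] If $\eps(t_n)N(n)\to0$, then $\Pro\big[g_n(\omega(0))\ne g_n(\omega(t_n))\big]\to0$.
\end{itemize}
\end{thm}

For a L\'evy process, $\eps(t)\asymp t$ if the paths have bounded variation, and $\eps(t)/t\to\infty$ as $t\downarrow 0$ otherwise (Lemma \ref{l.X}). So the conjectured threshold is correct in the first case and wrong in the second. For Brownian motion the threshold is $N(n)^{-2}$, which is of order $n^{-3/2}$ by \cite{O2}.

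The intuition is that a proportion about $\delta$ of the Voronoi edges are shorter than $\delta$, and displacements of size $\delta$ can flip them. Moving all the points by $\delta$ should thus act like resampling a proportion $\delta$ of the colors.

Exceptional times require the following finer estimate. It is the analogue of the upper bound proved for Bernoulli percolation by Tassion and Vanneuville \cite{TV}.

\begin{thm}\label{t.arms}
For every $j$ there is $C<\infty$ such that, for all $R\ge1$ and $t\in(0,1]$,
\[
\Pro\big[\omega(0),\omega(t)\in\arm_j(1,R)\big]\le C\,\frac{\alpha_j(R)^2}{\alpha_j\big(R\wedge\ell(\eps(t))\big)} .
\]
\end{thm}

\subsection{Some notations}

We write $B(x,r)=x+[-r,r]^2$, and $A(x;r,R)$ for the closed annulus between $\partial B(x,r)$ and $\partial B(x,R)$. The event $\arm_j(x;r,R)$ is the translate of $\arm_j(r,R)$. We omit $x$ when it is $0$. Arm events are the whole space if $r\ge R$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\Pro)$. The constants $c,C,a>0$ may change from line to line, and may depend on $j$ and on the law of $X$.

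We require arms to lie in the \emph{interior} of the region of their color. This changes no probability, and it makes $\arm_j(r,R)$ stable under small moves of the points.

Let $\Delta(x_1,\dots,x_4)=\det(1,x_i,|x_i|^2)_{i\le4}$. It vanishes when the four points lie on a circle or a line. A configuration is \textbf{non-degenerate} if $\Delta\neq0$ for all its quadruples. The edges between black and white cells then form disjoint loops and bi-infinite curves, called \textbf{interfaces}. Two distinct unbounded clusters are separated by a bi-infinite interface, and each side of such an interface is bordered by an unbounded cluster. Hence, for $m\ge2$,
\begin{equation}\label{e.count}
\text{at least $m$ unbounded clusters}\iff\text{at least $m-1$ bi-infinite interfaces}.
\end{equation}
A configuration is \textbf{generic} if it is non-degenerate and its tiling is transversal to the boundaries of the boxes under consideration. A \textbf{Delaunay circle} is a circle that passes through three points of the configuration and surrounds none.

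\subsection{Estimates for crossing and arm events}

The following estimates are proved in \cite{V1,V2} and collected in \cite[Section 1.5]{V3}. For $1\le r\le\rho\le R$,
\begin{equation}\label{e.QM}
c(r/R)^{C}\le\alpha_j(r,R)\le C(r/R)^{c},\qquad \alpha_j(r,R)\asymp\alpha_j(r,\rho)\,\alpha_j(\rho,R),
\end{equation}
\begin{equation}\label{e.4}
c(r/R)^{2-a}\le\alpha_4(r,R)\le C(r/R)^{1+a}.
\end{equation}
In particular $N(R)/N(r)\ge c(R/r)^a$, so that $\ell(u)\asymp\ell(u')$ when $u\asymp u'$. The probability of three alternating arms in a half-plane is at most $C(r/R)^2$.

Let $\harm_j(x;r,R)$ be the event that $\arm_j(x;r,R)$ has positive probability given $\omega\cap A(x;r,R)$. It depends only on the points in the annulus. Up to null sets, it contains $\arm_j(x;r,R)$ and it increases when the annulus shrinks. Moreover,
\begin{equation}\label{e.hat}
\Pro[\harm_j(r,R)]\le C\alpha_j(r,R).
\end{equation}

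\paragraph{Exponents.} For Theorems \ref{t.BM} and \ref{t.dim} only, we use that
\begin{equation}\label{e.exp}
\alpha_j(R)=R^{-\zeta_j+o(1)},\qquad \zeta_1=\frac5{48},\qquad\zeta_j=\frac{j^2-1}{12}\quad(j\text{ even}).
\end{equation}
The case $j=4$ is in \cite[Section 2.3]{O2}, given \cite{O3}. It suffices for the statements on $\cT_3$.

The other cases follow in the usual way from \cite[Section 3]{O1}, by which the interface loops have the same scaling limit as on the triangular lattice. Indeed, for $j$ even, $\arm_j(r,R)$ says that the interfaces cross the annulus at least $j$ times. Also, $\alpha_1(r,R)$ is within a factor $2$ of the probability that no interface loop in the annulus surrounds the inner box. Both events pass to the limit after changing the radii by a factor $2$. By \cite{LSW,SW}, the upper and lower limits of $\alpha_j(r,Lr)$ as $r\to\infty$ are therefore $L^{-\zeta_j+o(1)}$, and \eqref{e.QM} gives \eqref{e.exp}.

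\subsection{Organization of the paper}

\begin{itemize}
\item In Section \ref{s.freq}, we introduce a measure on spatial frequencies. It lets us replace the motion by a weaker noise which moves few points. We then state our two main estimates and deduce the results on exceptional times.
\item In Section \ref{s.dec}, we prove the decorrelation estimate. The central idea is to slide an added point along a line until it has no effect. This compares a displacement of size $\delta$ with a color noise of intensity $\delta$, up to an error that involves only a static four-arm probability.
\item In Section \ref{s.stab}, we prove that arm events are stable over short time intervals. This gives the upper bounds on dimensions.
\item The appendices contain simple properties of the motion, the second moment method, and the proof of Theorem \ref{t.NS} ii).
\end{itemize}

\section{The frequency measure of Voronoi percolation}\label{s.freq}

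\subsection{Definition of the frequency measure}

Every $F\in L^2(\Pro)$ has a chaos expansion $F=\sum_kI_k(u_k)$, with symmetric kernels $u_k$ on $(\R^2\times\{-1,1\})^k$ \cite[Chapter 18]{LP}. The spectral point process of \cite{BPY} is built from $|u_k|^2$. We use instead the unitary Fourier transform $\widehat u_k$ in the space variables.

\begin{defi}
The \textbf{frequency measure} $\sigma_F$ is the measure on finite sequences $\xi=(\xi_1,\dots,\xi_k)$ of vectors of $\R^2$ whose density is $k!\,|\widehat u_k(\xi)|^2$, averaged over the $k$ colors. Its total mass is $\|F\|^2$.
\end{defi}

Let $D_yF(\omega)=F(\omega+y)-F(\omega)$, where $\omega+y$ is $\omega$ with a point added at $y$. In expressions such as $\|D_yF\|$ and $\|D_{y+v}F-D_yF\|$, the added points have a common uniform color, which is averaged over. Assume that $\int\|D_yF\|^2dy<\infty$, as will be the case below. Then $D_yF=\sum_kkI_{k-1}(u_k(y,\cdot))$, so by Plancherel's theorem
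\begin{equation}\label{e.energy}
\int_{\R^2}\|D_{y+v}F-D_yF\|^2\,dy=\int\sum_i|e^{\mathrm{i}v\cdot\xi_i}-1|^2\,\sigma_F(d\xi).
\end{equation}

For a probability measure $\nu$ on $\R^2$, let $T_\nu F(\omega)=\E[F(\omega')\mid\omega]$, where $\omega'$ is obtained by displacing the points independently with law $\nu$. Consider the functionals
\[
e^{-\int\varphi}\prod_{x\in\omega}(1+\varphi(x))=\sum_kI_k(\varphi^{\otimes k})/k!\,,
\]
which span a dense subspace. On them, $T_\nu$ acts by replacing $\varphi$ with $\int\varphi(\cdot+v)\nu(dv)$. Hence \emph{$T_\nu$ multiplies $\widehat u_k(\xi)$ by $\prod_i\widehat\nu(\xi_i)$}, where $\widehat\nu$ is the characteristic function of $\nu$.

Fix $L_0\ge1$ and $\lambda\in(0,1/4]$. Let $\kappa\ne0$ be a symmetric measure of mass $|\kappa|\le1$ on $\{0<|v|\le L_0\}$, and put
\[
T=T_{\lambda\kappa+(1-\lambda|\kappa|)\delta_0},\qquad u=\int|v|\,\kappa(dv).
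\]
Under this noise, a point moves with probability at most $\lambda$, and by at most $L_0$. Let $\kappa_t$ be the law of $X_t-X_t'$ restricted to $\{0<|v|\le L_0\}$, where $X'$ is an independent copy of $X$.

\begin{lem}\label{l.freq}
Let $F$ be as above.
\begin{itemize}
\item[i)] We have $\displaystyle\int\kappa(dv)\int_{\R^2}\|D_{y+v}TF-D_yTF\|^2\,dy\le\|F\|^2/\lambda$.
\item[ii)] If $\kappa=\kappa_t$, then $\big|\E[F(\omega(0))F(\omega(t))]\big|\le\|TF\|^2$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\Phi(\xi)=\int(1-\cos v\cdot\xi)\,\kappa(dv)\in[0,2]$. Then $\sigma_{TF}$ has density $\prod_i(1-\lambda\Phi(\xi_i))^2$ with respect to $\sigma_F$. By \eqref{e.energy}, the left side of i) is at most
\[
\int 2\sum_i\Phi(\xi_i)\,e^{-2\lambda\sum_i\Phi(\xi_i)}\,\sigma_F(d\xi)\le\|F\|^2/\lambda .
\]
If $\nu$ is the law of $X_t$ and $\kappa=\kappa_t$, then
\[
|\widehat\nu|\le\tfrac12(1+|\widehat\nu|^2)\le1-\tfrac12\Phi\le(1-\lambda\Phi)^2 .
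\]
Since $|\langle F,T_\nu F\rangle|\le\int\prod_i|\widehat\nu(\xi_i)|\,\sigma_F(d\xi)$, this proves ii).
\end{proof}

\subsection{Main estimates}

For an event $E$, let $\psi(E)=\|T\un_E\|^2$. This is the probability that two conditionally independent noised versions of $\omega$ both belong to $E$.

\begin{thm}\label{t.T}
For every $L_0$, there is $\lambda\in(0,1/4]$ such that the following holds, uniformly in $\kappa$.
\begin{itemize}
\item[i)] For all $j$ and $R\ge1$, we have $\psi(\arm_j(1,R))\le C\alpha_j(R)^2/\alpha_j(R\wedge\ell(u))$, where $C=C(j,L_0)$.
\item[ii)] If $uN(n)\to\infty$, then $\Var(Tg_n)\to0$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorems \ref{t.arms} and \ref{t.NS} i) using Theorem \ref{t.T}]
Take $\kappa=\kappa_t$. By Lemma \ref{l.X}, we can choose $L_0$ so that $u\asymp\eps(t)$ for $t\in(0,1]$. Apply Lemma \ref{l.freq} ii) to $\un_{\arm_j(1,R)}$ and to $g_n-\E[g_n]$.
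\end{proof}

The second estimate controls a whole interval of times.

\begin{prop}\label{p.stab}
Fix $j$, $r\ge1$ and $\gamma\in(0,1)$. If $R$ is large enough and $t\in(0,1]$ satisfies $\eps(t)N(R)\le R^{-\gamma}$, then
\[
\Pro\big[\exists s\in[0,t]:\ \omega(s)\in\arm_j(r,R)\big]\le R^{\gamma}\alpha_j(R).
\]
\end{prop}

\subsection{Proofs of the results on exceptional times}

\begin{proof}[Proof of Theorem \ref{t.dim} using Theorem \ref{t.arms} and Proposition \ref{p.stab}]
Let $j=1$ if $m=1$, and $j=2m-2$ otherwise. By \eqref{e.exp}, we have $d_m=1-\frac43H\zeta_j$ and $\ell(u)=u^{-4/3+o(1)}$. The colored trajectories form a Poisson process, which is ergodic under translations of the plane. Hence $\dim\cT_m$ is a.s.\ constant.

\emph{Lower bound.} Let $0<\gamma<d_m$. Since $\eps(t)\ge t^{H+o(1)}$ as $t\downarrow0$, Theorem \ref{t.arms} gives
\begin{equation}\label{e.2nd}
\sup_{R\ge1}\ \frac1{\alpha_j(R)^2}\int_0^1t^{-\gamma}\,\Pro\big[\omega(0),\omega(t)\in\arm_j(1,R)\big]\,dt<\infty .
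\end{equation}
By Lemma \ref{l.2nd}, with positive probability there is a set of dimension at least $\gamma$ of times $t$ at which $\omega(t)$ is non-degenerate and belongs to $\arm_j(2,R)$ for all $R$. Only finitely many cells meet $B(0,2)$. So at such a time there is an unbounded black cluster if $j=1$, and there are $j$ disjoint half-infinite interfaces if $j$ is even. In both cases $t\in\cT_m$, by \eqref{e.count}.

\emph{Upper bound.} Let $t\in\cT_m$. By Lemma \ref{l.deg}, we can make $\omega(t)$ non-degenerate by moving finitely many points slightly. This creates no new adjacency between cells and destroys only finitely many, so there are still at least $m$ unbounded clusters. The coloring changes only in a bounded set. By \eqref{e.count}, there is therefore an integer $r$ such that $\omega(t)\in\arm_j(r,R)$ for all $R$, up to exchanging the colors if $m=1$.

Fix $r$ and a small $\gamma>0$. Choose $t_n\downarrow0$ such that $\eps(t_n)=t_n^{H+o(1)}$, and let $R_n=\eps(t_n)^{-1/(3/4+2\gamma)}$. Cover $[0,1]$ by $\lceil1/t_n\rceil$ intervals of length $t_n$. By Proposition \ref{p.stab} and stationarity, the expected number of intervals during which $\arm_j(r,R_n)$ occurs is at most
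\[
t_n^{-1+H(\zeta_j-\gamma)/(3/4+2\gamma)+o(1)} .
\]
The exponent tends to $-d_m$ as $\gamma\to0$. By Fatou's lemma, $\cT_m\cap[0,1]$ is a.s.\ empty if $d_m<0$, and has dimension at most $d_m$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.BM}]
Take $H=1/2$. At every time of $\cT_3$, two unbounded clusters have the same color. The dimensions of the two corresponding subsets of $\cT_3$ are a.s.\ constant, and they are equal by symmetry. So both are $1/6$.
\end{proof}

\section{Proofs of the decorrelation estimates}\label{s.dec}

\subsection{Preliminary results and pivotal events}

A \textbf{test function} $h$ is the indicator of an event $\arm_j(r,R)$, or of the left-right black crossing of a square. Its \textbf{domain} $U$ is the annulus or the square.

\begin{lem}\label{l.top}
Let $h$ be a test function with domain $U\supseteq B(x,d)$. All the configurations at which $h$ is evaluated below are assumed generic.
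\begin{itemize}
\item[i)] If two configurations induce the same coloring outside $B(x,b)$ and give different values to $h$, then both belong to $\arm_4(x;b,d)$.
\item[ii)] Add a point to a generic configuration $\omega$, and move it along a segment in such a way that its cell stays in the interior of $B(x,d)$. If the segment meets no Delaunay circle of $\omega$, then $h$ has the same value at both ends.
\end{itemize}
\end{lem}
\begin{proof}
The interfaces inside $B(x,d)$ pair up their endpoints on $\partial B(x,d)$. This pairing and the coloring outside the box determine all the connections between boundary arcs of $U$, as well as the number of interfaces that cross the annulus $U$. So they determine $h$.

In i), if at most two interfaces cross $A(x;b,d)$, then the pairing is the same in both configurations. Otherwise there are four alternating arms. In ii), no vertex of the tiling degenerates during the motion. So the interfaces move by an isotopy, and the pairing is constant.
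\end{proof}

To handle spatial dependence, we use a variant of the density events of \cite{V1}. Let the \textbf{shield} $\Sh(x,b)$ be the event that every location on $\partial B(x,3b)$ is within distance $b$ of a point of $\omega$. It depends only on $\omega\cap A(x;2b,4b)$, and it fails with probability at most $Ce^{-cb^2}$. Since cells are convex, on this event:
\begin{itemize}
\item the cell of any point of $B(x,b)$, present or added, lies in $B(x,3b)$;
\item the tiling in $B(x,3b)$ depends only on the points in $B(x,4b)$.
\end{itemize}
The second property also controls circles. The center of a Delaunay circle through $y$ belongs to the cell of $y$ in $\omega+y$. Hence, on $\Sh(x,b)$, the Delaunay circles that meet $B(x,b)$ are determined by $\omega\cap B(x,4b)$. By Euler's formula, their number is at most $2|\omega\cap B(x,4b)|$.

For $b\ge1$, define
\begin{equation}\label{e.piv}
\Piv(x;b,d)=\harm_4(x;5b,d)\cup\bigcup_{k\ge1}\Big(\Sh(x,2^{k-1}b)^c\cap\harm_4(x;5\cdot2^kb,d)\Big),
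\end{equation}
where the union stops at the first $k\ge0$ such that $5\cdot2^kb\ge d$.

\begin{lem}\label{l.piv}
The event $\Piv(x;b,d)$ depends only on $\omega\cap A(x;2b,d)$ and has probability at most $C\alpha_4(b,d)$. Let $h$ be a test function with domain $U\supseteq B(x,d)$. For almost every $\omega$, if two generic configurations that agree with $\omega$ outside $B(x,b)$ give different values to $h$, then $\omega\in\Piv(x;b,d)$.
\end{lem}
\begin{proof}
The two events in each term of \eqref{e.piv} are independent. The probability is thus at most $C\sum_{k\ge0}e^{-c4^k}\alpha_4(5\cdot2^kb,d)\le C\alpha_4(b,d)$, by \eqref{e.QM} and \eqref{e.hat}. For the last claim, take the first $k$ such that $\Sh(x,2^kb)$ holds or $5\cdot 2^kb\ge d$, and apply Lemma \ref{l.top} i).
\end{proof}

The next standard lemma lets us keep away from the sides of the square. Let $g_n^\gamma$ be the indicator of the left-right black crossing of $[-\gamma n,(1+\gamma)n]^2$.

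\begin{lem}\label{l.cont}
For small $\gamma>0$, we have $\limsup_n\Pro[g_n\ne g_n^\gamma]\le C\gamma^{c}$.
\end{lem}
\begin{proof}
Both events have probability $1/2$, and both contain the crossing of $[-\gamma n,(1+\gamma)n]\times[0,n]$. So it suffices to bound the probability of losing a crossing when one side of the rectangle, say the left one, is pushed out by $\gamma n$.

If this happens, a black crossing of the old rectangle starts from some $z$ on its left side. Also, a white top-bottom crossing of the new rectangle meets the horizontal segment of length $\gamma n$ to the left of $z$. If $z$ is at distance at least $2\gamma^{1/3}n$ from the corners, there are three alternating half-plane arms from scale $\gamma n$ to scale $\gamma^{1/3}n$, around one of $C/\gamma$ boxes. This has probability at most $C\gamma^{1/3}$. Otherwise there is one arm from scale $\gamma^{1/3}n$ to scale $n/2$ around a corner.
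\end{proof}

\subsection{Proof of Theorem \ref{t.T}}

From now on, constants may depend on $L_0$ but not on $\kappa$. The quantity $\psi$ is translation invariant, $\psi(E)\le\Pro[E]$, and $\psi^{1/2}$ is subadditive. Moreover,
\begin{equation}\label{e.indep}
\psi(E\cap E')=\psi(E)\psi(E')\quad\text{if $E,E'$ depend on regions more than $2L_0$ apart.}
\end{equation}

\paragraph{Step 1: four arms under the frozen dynamics.} Let $P_s$ be the semigroup of the frozen dynamics. We extract the following estimate from \cite{V3}.

\begin{prop}\label{p.frozen}
There are absolute constants $a,C>0$ such that, for all integers $n\ge r\ge C$, if $f=\un_{\harm_4(r,n)}$ and $s=1/N(r)$, then $\langle f,P_sf\rangle\le C(r/n)^{2+a}$.
\end{prop}

Let us state the results that we use. Let $\cS$ be the annealed spectral sample of $g_n$ \cite[Definition 2.2]{V3}, which is a random finite subset of the plane. Let $k$ be the number of unit squares of $\Z^2$ that meet $\cS$. Lemma 3.6 of \cite{V3} and the first estimate displayed in the proof of Theorem 2.5 there give, for $1\le\rho\le n$,
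\begin{equation}\label{e.tail}
\Pro[0<k<N(\rho)]\le C\Big(\frac n\rho\,\alpha_4(\rho,n)\Big)^2+\frac Cn .
\end{equation}

For a Borel set $W$, let $\omega',\omega''$ be two configurations with the same points, the same colors outside $W$, and independent colors in $W$. There is a square $Q_n\subseteq[0,n]^2$ of side $cn$ with the following property. Let $r\in[C,cn]$ be an integer, let $B=B(y,r)$ with $y\in Q_n\cap\Z^2$, and let $W$ be disjoint from $B$. Let $Y_B$ be the number of unit squares of $B$ that meet $\cS$. Then there is $\beta\ge\Pro[\omega',\omega''\in\harm_4(y;r,n)]$ such that
\begin{equation}\label{e.moments}
\E[Y_B;\,\cS\cap W=\emptyset]\ge cN(r)\beta,\qquad\E[Y_B^2;\,\cS\cap W=\emptyset]\le CN(r)^2\beta .
\end{equation}
Here $\beta$ is the quantity $\widehat\beta_4^{an,W}(y;r,d_0)$ of \cite[Section 3.3]{V3}, where $d_0$ is the distance from $y$ to $\partial[0,n]^2$. We place $Q_n$ so that $d_0\asymp n$. The two boundary factors in Claims 3.26 and 3.27 of \cite{V3} are then of order $1$.

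The first bound in \eqref{e.moments} is the proof of \cite[Lemma 3.16]{V3} (through Claim 3.27), summed over the unit squares of $B(y,r/3)$. For the second, apply \cite[Lemma 3.15]{V3} to the box $B(y,3r)$ and the set $W\setminus B(y,3r)$, and sum over pairs of squares using \eqref{e.4}. Then use \cite[Claim 3.26]{V3}, and \cite[Lemma 3.25]{V3} to return from the inner radius $3r$ to $r$.

\begin{proof}[Proof of Proposition \ref{p.frozen}]
We may assume that $r\le cn$. By \eqref{e.moments} and Jensen's inequality for the law biased by $Y_B\un_{\cS\cap W=\emptyset}$,
\[
\E\big[Y_Be^{-sY_B};\,\cS\cap W=\emptyset\big]\ge cN(r)\,\Pro\big[\omega',\omega''\in\harm_4(y;r,n)\big].
\]
Select each unit square independently with probability $1-e^{-s}$, let $W$ be the union of the selected squares minus $B$, and average. The left side becomes $\E[Y_Be^{-sk}]$.

On the right side, expand the indicator in the Fourier--Walsh basis of the colors, given the tiling. A finite set $S$ of points receives the weight $e^{-sk(S)}\ge e^{-s|S|}$, where $k(S)$ is the number of unit squares that it meets. So the averaged probability is at least $\langle f,P_sf\rangle$.

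Now sum over $c(n/r)^2$ disjoint boxes $B$. With $\rho=\sqrt{rn}$, we obtain
\[
(n/r)^2\langle f,P_sf\rangle\le C\,\E[ske^{-sk}]\le C\,\Pro[0<k<N(\rho)]+C\frac{N(r)}{N(\rho)} .
\]
The result follows from \eqref{e.tail} and \eqref{e.4}.
\end{proof}

\paragraph{Step 2: sliding a point.} The next proposition is the main step. It is in the spirit of path comparisons of Dirichlet forms \cite{DS} and of the Aizenman--Grimmett argument \cite{AG}. The gain comes from the following fact: of the $L/|v|$ small steps along the path, only $O(L^2)$ matter, however small $v$ is.

\begin{prop}\label{p.slide}
Let $h$ be a test function with domain $U$, let $L\ge L_0$ and let $d\ge100L$. Let $V$ be a Borel set of area $|V|$ such that $B(x,d)\subseteq U$ for all $x\in V$. Then $g=Th$ satisfies
\[
\int_V\|D_xg\|^2\,dx\le\frac{CL^3}{\lambda u}+C\big(L^2e^{-cL}+\lambda L^8\big)\,|V|\,\alpha_4(d),
\]
where $c$ and $C$ depend only on $L_0$.
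\end{prop}
\begin{proof}
Fix the color of the added point, $x\in V$, and $v$ with $0<|v|\le L_0$. Let $x_i=x+iv$ for $0\le i\le m:=\lfloor L/|v|\rfloor$, and let $\Lambda=B(x,8L)$.

Call $x_i$ \emph{neutral} if $\Sh(x_i,1)$ holds and all the points of $\omega$ in $B(x_i,4)$ have the color of the added point. Adding the point at a neutral location does not change the coloring of the plane. Let $G$ be the event that
\[
\Sh(x,2L)\text{ holds},\qquad|\omega\cap\Lambda|\le1000L^2,\qquad\text{some $x_i$ is neutral}.
\]
This event depends only on $\omega\cap\Lambda$. At least $cL$ of the boxes $B(x_i,4)$ are disjoint, so $\Pro[G^c]\le Ce^{-cL}$.

On $G$, let $x_{i_*}$ be the first neutral location. Let $I$ be the set of $i<i_*$ such that $[x_i,x_{i+1}]$ meets a Delaunay circle of $\omega$. Outside $G$, let $I=\emptyset$. A circle meets at most four of these segments, so $|I|\le CL^2$. Also, $I$ depends only on $\omega\cap\Lambda$. Suppose that $\omega\in G$ and that $\omega'$ agrees with $\omega$ in $\Lambda$ (and is generic, with or without the added points). Then $D_{x_{i_*}}h(\omega')=0$. By telescoping and Lemma \ref{l.top} ii),
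\begin{equation}\label{e.tele}
D_xh(\omega')=\sum_{i\in I}\big(D_{x_i}h-D_{x_{i+1}}h\big)(\omega').
\end{equation}

Now let $\omega'$ be the noised version of $\omega$, and let $w$ be an independent displacement with the law that defines $T$. Then $D_yg(\omega)=\E[D_{y+w}h(\omega')\mid\omega]$. Hence
\[
D_xg-\sum_{i\in I}\big(D_{x_i}g-D_{x_{i+1}}g\big)=\E[Z\mid\omega],
\]
where
\[
Z=D_{x+w}h(\omega')-\sum_{i\in I}\big(D_{x_i+w}h-D_{x_{i+1}+w}h\big)(\omega').
\]
Let $E$ be the event that $w=0$ and that no point which actually moves starts or ends in $\Lambda$. Then $\Pro[E^c]\le C\lambda L^2$, and $Z=0$ on $G\cap E$ by \eqref{e.tele}. By Lemma \ref{l.piv}, all the terms of $Z$ vanish unless $\omega'\in\Piv(x;8L,d)$. So
\[
|Z|\le\un_{\omega'\in\Piv(x;8L,d)}\big(\un_{G^c}+CL^2\un_{E^c}\big).
\]
The first factor depends on the points that end outside $B(x,15L)$. The second depends on $w$ and on points that end in $B(x,9L)$. So the two factors are independent. Since $\alpha_4(8L,d)\le CL^2\alpha_4(d)$, we get
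\[
\E[Z^2]\le\mathcal R:=C\big(L^2e^{-cL}+\lambda L^8\big)\alpha_4(d).
\]

By the Cauchy--Schwarz inequality on $I$,
\[
\|D_xg\|^2\le CL^2\sum_{i<m}\|D_{x_{i+1}}g-D_{x_i}g\|^2+2\mathcal R .
\]
Integrating over $x\in V$ and using $m\le L/|v|$ gives
\[
|v|\int_V\|D_xg\|^2dx\le CL^3\int_{\R^2}\|D_{y+v}g-D_yg\|^2dy+2|v|\,|V|\,\mathcal R .
\]
It remains to integrate against $\kappa(dv)$ and to apply Lemma \ref{l.freq} i).
\end{proof}

\paragraph{Step 3: four arms under the displacement noise.} The importance of a decay faster than quadratic was identified in \cite{TV}. We obtain it here from a finite-size criterion.

\begin{prop}\label{p.super}
There are $\lambda,a>0$ and an integer $K$, depending only on $L_0$, such that for all $R\ge r\ge K\ell(u)$,
\[
\psi(\harm_4(r,R))\le C(r/R)^{2+a}\qquad\text{and}\qquad\psi(\Piv(x;r,R))\le C(r/R)^{2+a}.
\]
\end{prop}
\begin{proof}
Let $M$ be a large multiple of $12$ and let $r$ be a large integer. Put
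\[
h=\un_{\arm_4(3r,3Mr/4)},\quad g=Th,\quad V=A(4r,Mr/2),\quad f=\un_{\harm_4(5r,Mr/3)},\quad s=\frac1{N(5r)} .
\]
On $\Sh(0,r)\cap\Sh(0,Mr/4)$, the event $\harm_4(r,Mr)$ implies that $h=1$. Hence
\[
\psi(\harm_4(r,Mr))\le2\|g\|^2+Ce^{-cr^2}.
\]

Let $P_s^V$ be the frozen semigroup that resamples only the colors in $V$. We have $h\le f$, the function $Tf$ depends only on $\omega\cap V$, and $T$ commutes with $P_s$. Thus
\[
0\le P_s^Vg\le P_s^VTf=P_sTf=TP_sf .
\]
By Proposition \ref{p.frozen}, $\|P_s^Vg\|^2\le\langle f,P_sf\rangle\le CM^{-2-a}$. We may assume that $a\le1$.

Next, expand $g$ in the Fourier--Walsh basis of the colors, and use $(1-e^{-z})^2\le z$ and the Mecke formula. This gives
\[
\|g-P^V_sg\|^2\le s\,\E\Big[\sum_S\widehat g(S)^2\,|S\cap V|\Big]\le s\int_V\|D_xg\|^2dx .
\]
By Proposition \ref{p.slide} with $d=r$, the right side is at most
\[
\frac{CL^3}{\lambda uN(r)}+CM^2\big(L^2e^{-cL}+\lambda L^8\big).
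\]
Given $M$, choose $L$ large, then $\lambda$ small, and then $K\ge100L$ large. For $r\ge K\ell(u)$, both this bound and $e^{-cr^2}$ are then at most $M^{-3}$. So $\psi(\harm_4(r,Mr))\le CM^{-2-a}$, with $C$ independent of $M$.

Fix $M$ such that this is at most $(2M)^{-2-a/2}$. Apply \eqref{e.indep} to the annuli $A((2M)^kr,M(2M)^kr)$. This gives the first estimate, with $a/2$ in place of $a$. The second follows from \eqref{e.piv}, \eqref{e.indep} and the subadditivity of $\psi^{1/2}$.
\end{proof}

From now on $\lambda$ and $K$ are fixed, and $b=K\ell(u)$. A \textbf{block} is a square of the grid $b\Z^2$.

\paragraph{Step 4: all arm events.} We use the Efron--Stein inequality, as in \cite{AGMT}. As in \cite{TV}, we vary only the configuration away from the boundary. Let $\mathcal B$ be a finite set of blocks, and let $\mathcal F$ be generated by the points outside these blocks. Let $\E_B$ denote the average over the configuration in $B$. For $F\in L^2(\Pro)$,
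\begin{equation}\label{e.ES}
\|F\|^2\le\big\|\E[F\mid\mathcal F]\big\|^2+\sum_{B\in\mathcal B}\|F-\E_BF\|^2 .
\end{equation}

Suppose that $F=Tf$ for an indicator $f$, and let $x$ be the center of $B$. Then
\[
F-\E_BF=\E[f(\omega')-f(\widetilde\omega')\mid\omega].
\]
Here $\omega'$ is the noised version of $\omega$, and $\widetilde\omega'$ is obtained in the same way after resampling the points of $\omega$ in $B$, with the same displacements for the other points. Both configurations have law $\Pro$, and they agree outside $B(x,b)$. Therefore, for any event $E$,
\begin{equation}\label{e.infl}
\text{if a.s.\ }f(\omega')\ne f(\widetilde\omega')\text{ implies }\omega'\in E,\quad\text{then}\quad\|F-\E_BF\|^2\le\psi(E).
\end{equation}

\begin{prop}\label{p.all}
For every $j$, there is $K_j$ such that $\psi(\harm_j(r,R))\le C\alpha_j(r,R)^2$ whenever $r\ge K_jb$.
\end{prop}
\begin{proof}
By \eqref{e.QM} and \eqref{e.hat}, there is $C_0\ge1$ such that $\Pro[\harm_j(3r,R/3)]^2\le C_0\alpha_j(r,R)^2$ for all $r,R\ge1$. We prove the bound with $C=2C_0$, by induction on $\lceil\log_2(R/r)\rceil$. It holds if $R\le9r$.

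Otherwise, apply \eqref{e.ES} with $f=\un_{\harm_j(r,R)}$ and $F=Tf$, where $\mathcal B$ is the set of blocks that meet $A(2r,R/2)$. We have $F\le T\un_{\harm_j(3r,R/3)}$, and the latter function is independent of $\mathcal F$. So the first term of \eqref{e.ES} is at most $C_0\alpha_j(r,R)^2$.

Let $B\in\mathcal B$ have center $x$, and let $\rho=\|x\|_\infty$. If $K_j\ge100$, then $B(x,\rho/8)\subseteq A(r,R)$. We claim that \eqref{e.infl} applies with
\[
E=\harm_j(r,\rho/2)\cap\Piv(x;b,\rho/8)\cap\harm_j(2\rho,R).
\]
Indeed, suppose that $f(\omega')\ne f(\widetilde\omega')$. One of the two configurations belongs to $\harm_j(r,R)$, and they agree outside $B(x,b)$. This gives the first and third events. Moreover, with positive probability, a common Poisson completion outside $A(r,R)$ puts exactly one of them in $\arm_j(r,R)$. Lemma \ref{l.piv} then gives the second event.

The annuli $A(r,\rho/2)$ and $A(2\rho,R)$ have ratio at most $R/(2r)$, so the induction hypothesis applies to them. By \eqref{e.indep}, Proposition \ref{p.super} and \eqref{e.QM},
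\[
\psi(E)\le C\,C_0^2\,(b/\rho)^{2+a}\,\alpha_j(r,R)^2 .
\]
The sum of $(b/\rho)^{2+a}$ over $B\in\mathcal B$ is at most $C(b/r)^a\le CK_j^{-a}$. If $K_j$ is large enough, the second term of \eqref{e.ES} is thus at most $C_0\alpha_j(r,R)^2$. This closes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.T}]
i) Let $r=K_jb\asymp\ell(u)$. If $R\le2r$, the bound $\psi(\arm_j(1,R))\le\alpha_j(R)$ suffices. Otherwise, \eqref{e.indep} and Proposition \ref{p.all} give
\[
\psi(\arm_j(1,R))\le\Pro[\harm_j(1,r)]\,\psi(\harm_j(2r,R))\le C\alpha_j(r)\alpha_j(2r,R)^2\le C\alpha_j(R)^2/\alpha_j(r).
\]

ii) The assumption implies that $b/n\to0$. Fix $\gamma>0$. Apply \eqref{e.ES} to $F=Tg_n^\gamma-1/2$, where $\mathcal B$ is the set of blocks that meet $[-\gamma n/2,(1+\gamma/2)n]^2$. By \eqref{e.infl}, Lemma \ref{l.piv} and Proposition \ref{p.super}, the sum over blocks is at most
\[
C(n/b)^2\big(b/(\gamma n)\big)^{2+a}=o(1).
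\]
Up to an error $o(1)$ in $L^2$, the function $Tg_n$ depends only on the points in these blocks. So $\|\E[F\mid\mathcal F]\|\le\|g_n^\gamma-g_n\|+o(1)$. Hence $\Var(Tg_n)^{1/2}\le2\|g_n^\gamma-g_n\|+o(1)$. We conclude by Lemma \ref{l.cont}, letting $\gamma\to0$.
\end{proof}

\section{Stability of arm events over short time intervals}\label{s.stab}

In this section, we prove Proposition \ref{p.stab}. The induction on scales is inspired by the stability arguments of \cite{Kes,GPS18}. There are two additional difficulties. A connection can switch infinitely often in a finite time, and jumps correlate distant regions.

Write $\eps=\eps(t)$, so that $\eps\le CR^{-\gamma}$. Fix $p\ge5$ such that $\alpha_j(R)\ge R^{-p}$ for large $R$, and call an event \textbf{negligible} if its probability is $O(R^{-p})$. We will choose the constants $K,m,\theta,M$ in this order, and then take $R$ large. In expressions such as $R^{C\theta}$, the constant $C$ depends neither on $\theta$ nor on $M$. In this section, $b=R^\theta$.

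\paragraph{Step 1: hybrid configurations.} We use the terminology of Appendix \ref{a.simple}. During $[0,t]$, each point stays within distance $1$ of its \emph{marks}. It is \emph{calm} if it has only one mark, and \emph{restless} otherwise. A calm point $x$ moves by at most $\delta_x\le1$.

By Lemma \ref{l.X} and translation invariance, the marks of restless points have intensity $O(\eps)$. For the same reason, if $K$ is large, it is negligible that a point with more than $K$ marks has a mark in $B(0,3R)$. We delete all the points with more than $K$ marks. Outside a negligible event, this changes no color in $B(0,R)$ during $[0,t]$.

Let $\omega^c$ be the set of initial positions of the calm points. It is a Poisson process of intensity $1-O(\eps)$, independent of the restless points. A \textbf{hybrid} is any configuration obtained from $\omega^c$ as follows:
\begin{itemize}
\item each point $x$ is moved by less than $\delta_x+\eps$;
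\item a locally finite set of colored points is added, each at distance less than $2$ from a mark of a restless point.
\end{itemize}
For every $s\le t$, the configuration $\omega(s)$ is a hybrid.

\paragraph{Step 2: exceptional annuli.} Let $r_k=100b(2M)^k$, for the indices $k\ge0$ such that $r_k\le2R$. We treat the given value of $j$ and the value $4$ simultaneously. For $x\in\R^2$, define the following events.
\begin{itemize}
\item $\mathrm{Den}_k(x)$: every location within distance $20b$ of $A(x;r_k,Mr_k)$ is within distance $b$ of $\omega^c$. Its complement is negligible.
\item $\mathrm{Base}^j_k(x)$: the event $\mathrm{Den}_k(x)$ holds, and $\omega^c\in\arm_j(x;3r_k,Mr_k/3)$.
\item $\mathrm{Exc}^j_k(x)$: the event $\mathrm{Den}_k(x)$ holds, some hybrid belongs to $\arm_j(x;r_k,Mr_k)$, and $\mathrm{Base}^j_k(x)$ fails.
\end{itemize}
These events depend only on the calm points and the marks within distance $30b$ of $A(x;r_k,Mr_k)$. For a fixed $x$, these neighborhoods are disjoint. We will prove by induction on $k$ that
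\begin{equation}\label{e.exc}
\Pro[\mathrm{Exc}^j_k(x)]\le R^{-\gamma/2}.
\end{equation}

\paragraph{Step 3: few annuli are exceptional.} Assume that \eqref{e.exc} holds for all indices $i<k$. Each trajectory is relevant to at most $K$ of the events $\mathrm{Exc}^j_i(x)$. Classify the trajectories according to the set of indices to which they are relevant. This gives independent Poisson processes.

Finner's inequality \cite{Fin} says that if each of finitely many independent variables is used by at most $K$ of the events $E_i$, then $\Pro[\bigcap E_i]\le\prod\Pro[E_i]^{1/K}$. So any $m$ of our events occur together with probability at most $R^{-m\gamma/(2K)}$. Fix $m>2Kp/\gamma$. Since $k\le\log R$, it is negligible that $m$ or more of them occur.

Let $\Gamma^j_k(x)$ be the event that $\mathrm{Base}^j_i(x)$ holds for all but at most $m$ indices $i<k$. We have shown that, outside a negligible event,
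\begin{equation}\label{e.incl}
\text{if some hybrid belongs to $\arm_j(x;r_0,r_k/2)$, then $\Gamma^j_k(x)$ holds.}
\end{equation}
The events $\mathrm{Base}^j_i(x)$ are independent. By scaling and \eqref{e.QM}, their probabilities are at most $C\alpha_j(r_i,r_{i+1})$, with $C$ independent of $M$. Using \eqref{e.QM} again,
\begin{equation}\label{e.Gamma}
\Pro[\Gamma_k^j(x)]\le C(M)\,(k+1)^m\,C^k\,\alpha_j(r_0,r_k)\le R^{C\theta}\alpha_j(r_k),
\end{equation}
provided that $M$ is large enough for $C^k\le R^\theta$ to hold.

\paragraph{Step 4: the induction.} Suppose that $\mathrm{Exc}^j_k(0)$ holds, and take a hybrid in $\arm_j(r_k,Mr_k)$. Remove, one at a time, the added points that lie in $A(2r_k,Mr_k/2)$. Then slide the calm points of this annulus back to their initial positions along segments, one at a time. All the intermediate configurations are hybrids. Since the arm event is open, we may assume that the configurations before and after each step are generic, with or without the point concerned.

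At the end, the coloring of $A(3r_k,Mr_k/3)$ is that of $\omega^c$. Since $\mathrm{Base}^j_k(0)$ fails, the arm event has been lost at some step. Let $z\in b\Z^2$ be nearest to the point concerned by this step. By $\mathrm{Den}_k(0)$, the step changes colors only in $B(z,4b)$. Moreover, $B(z,r_k/2)\subseteq A(r_k,Mr_k)$. Lemma \ref{l.top} now gives two conclusions:
\begin{itemize}
\item[(a)] some hybrid belongs to $\arm_4(z;r_0,r_k/2)$;
\item[(b)] the box $B(z,10b)$ contains a mark of a restless point, or it contains four points of $\omega^c$ that are cocircular in some hybrid.
\end{itemize}
Four points as in (b) satisfy $|\Delta|\le Cb^3\sum_{i\le4}(\delta_{x_i}+\eps)$ at their initial positions. By \eqref{e.vol}, Lemma \ref{l.X} and Jensen's inequality, (b) has probability at most $R^{C\theta}\eps^{1-\theta}$. Furthermore, (b) is independent of $\Gamma^4_k(z)$, which depends only on the calm points outside $B(z,60b)$.

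We sum over $z$, using \eqref{e.incl} and \eqref{e.Gamma} with four arms:
\[
\Pro[\mathrm{Exc}^j_k(0)]\le CM^2r_k^2\Big(R^{C\theta}\eps^{1-\theta}\alpha_4(r_k)+R^{-p}\Big)\le R^{C\theta}\big(\eps N(R)\big)^{1-\theta}+O(R^{2-p}).
\]
Since $\eps N(R)\le R^{-\gamma}$, this is at most $R^{-\gamma/2}$ if $\theta$ is small. This proves \eqref{e.exc}, including the case $k=0$, where \eqref{e.incl} is trivial.

Finally, apply \eqref{e.incl} and \eqref{e.Gamma} at $x=0$, with the largest $k$ such that $r_k\le2R$. For large $R$ we have $r\le r_0$, and so
\[
\Pro\big[\exists s\le t:\ \omega(s)\in\arm_j(r,R)\big]\le R^{C\theta}\alpha_j(R)+O(R^{-p})\le R^\gamma\alpha_j(R).
\]
This ends the proof of Proposition \ref{p.stab}.\qed

\appendix

\section{Simple properties of the dynamical processes}\label{a.simple}

Let $\delta(t)=\sup_{s\le t}|X_s|$. The first \textbf{mark} of a trajectory is its initial position. Each later mark is its position when it first exits the closed unit disc around the previous mark. Let $n(t)$ be the number of marks up to time $t$. The trajectory is \textbf{calm} on $[0,t]$ if $n(t)=1$, and \textbf{restless} otherwise.

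\begin{lem}\label{l.X}
There is $L_0\ge1$ such that, for $t\in(0,1]$,
\[
ct\le\eps(t)\le Ct^c,\qquad\E[1\wedge\delta(t)]\le C\eps(t),\qquad\int|v|\,\kappa_t(dv)\asymp\eps(t).
\]
For small $t$ and every integer $K\ge1$, we have $\E[n(t);\,n(t)>K]\le C_K\eps(t)^K$. If $X$ is a L\'evy process, then $\eps(t)\asymp t$ when $X$ has bounded variation, and $\eps(t)/t\to\infty$ as $t\downarrow0$ otherwise.
\end{lem}
\begin{proof}
For fractional Brownian motion, the first three estimates follow from scaling. Moreover, $n(1)$ has all its moments by H\"older continuity, and $\Pro[\delta(t)\ge1]$ decays faster than any power of $t$. This gives the fourth.

For a L\'evy process, write $X_t=v_0t+M_t+J_t$. Here $J$ is a compound Poisson process, and $M$ is an independent centered L\'evy process with bounded jumps. Since $X$ is not deterministic, we can take $M\ne0$. Let $Z=M-M'$, where $M'$ is an independent copy of $M$, and let $m(t)=\E|Z_t|$. The function $m$ is positive, non-decreasing and subadditive, and $\E|Z_t|^2=Ct$. So $ct\le m(t)\le C\sqrt t$ on $(0,1]$.

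By Jensen's and L\'evy's inequalities, $\E\sup_{s\le t}|M_s|\le\E\sup_{s\le t}|Z_s|\le2m(t)$. Hence
\[
\eps(t)\le\E[1\wedge\delta(t)]\le Cm(t).
\]
If $L_0$ is large, then $\E[|Z_t|;\,|Z_t|>L_0]\le Ct/L_0\le m(t)/2$. Restricting to the event that $J$ and $J'$ do not jump before time $1$, we get
\[
c\,m(t)\le\int|v|\,\kappa_t(dv)\le2L_0\,\eps(t).
\]
So all these quantities are comparable.

As $k\to\infty$, $2^km(2^{-k})$ increases to the expected variation of $Z$ on $[0,1]$. This is finite exactly when $X$ has bounded variation. Finally, the strong Markov property gives $\Pro[n(t)>K]\le\Pro[\delta(t)\ge1]^K\le(C\eps(t))^K$.
\end{proof}

It follows that only finitely many points visit a bounded set in a bounded time. On a short time interval, the calm points form a Poisson process of positive intensity, and each stays within distance $1$ of its initial position. So a.s.\ all the cells are bounded at all times.

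We also use the following bound, for $b\ge1$, $\theta\in(0,1)$ and $z>0$:
\begin{equation}\label{e.vol}
\mathrm{Leb}\big\{(x_1,\dots,x_4)\in B(0,b)^4:\ |\Delta|\le z\big\}\le C_\theta\,b^8z^{1-\theta}.
\end{equation}
To prove it, let $D=|\det(x_2-x_1,x_3-x_1)|$. As a function of $x_4$, we have $|\Delta|=D\,\big||x_4-o|^2-\rho^2\big|$, where $o$ and $\rho$ are the center and radius of the circle through $x_1,x_2,x_3$. So the admissible $x_4$ form a set of area at most $\min(4b^2,2\pi z/D)\le Cb^{2\theta}(z/D)^{1-\theta}$. It remains to integrate $D^{-(1-\theta)}$, which is locally integrable.

\begin{lem}\label{l.deg}
Almost surely, at every time there is a finite set of points that meets all the quadruples with $\Delta=0$.
\end{lem}
\begin{proof}
Fix $R$. Let $q(t)$ be the expected number of quadruples that lie in $B(0,R)$ and satisfy $\Delta=0$ at some time of $[0,t]$. By Lemma \ref{l.X}, those that contain a restless point contribute $O(\eps(t))$. By \eqref{e.vol} with $\theta=1/2$, the others contribute $O(\eps(t)^{1/2})$. So $q(t)\le C_Rt^c$, with $c$ independent of $R$.

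By the Mecke formula, the probability that there are $m$ disjoint such quadruples is at most $q(t)^m$. Fix $m>1/c$, cover a bounded time interval by $O(1/t)$ intervals of length $t$, and let $t\to0$. We find that a.s.\ there are never $m$ disjoint quadruples with $\Delta=0$. The union of a maximal disjoint family is the required set.
\end{proof}

\section{The second moment method}\label{a.2nd}

We follow \cite{HPS,SS}. We must also ensure that the limiting times are non-degenerate, since two black clusters could otherwise touch at a vertex.

\begin{lem}\label{l.2nd}
Assume that \eqref{e.2nd} holds for some $\gamma\in(0,1)$. Then, with positive probability, there is a set of dimension at least $\gamma$ of times $t$ at which $\omega(t)$ is non-degenerate and belongs to $\arm_j(2,R)$ for all $R$.
\end{lem}
\begin{proof}
For $k\ge0$, let $G_k$ be the event that $|\Delta|\ge z_k$ for all the quadruples in the interior of $B(0,2^k)$. By independence, \eqref{e.QM} and \eqref{e.hat},
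\[
\Pro[\arm_j(1,R)\setminus G_k]\le\Pro[G_k^c]\,\Pro[\harm_j(2^k,R)]\le C_k\,\Pro[G_k^c]\,\alpha_j(R).
\]
Choose $z_k>0$ so that $C_k\Pro[G_k^c]\le2^{-k-2}$. Then $E_R=\arm_j(1,R)\cap\bigcap_kG_k$ has probability at least $\alpha_j(R)/2$.

Let $\mu_R$ be the measure on $[0,1]$ with density $\un_{\omega(t)\in E_R}/\alpha_j(R)$. Its expected mass is at least $1/2$. By \eqref{e.2nd}, its energy $\iint|s-t|^{-\gamma}\mu_R(ds)\mu_R(dt)$ has bounded expectation, and this energy dominates the square of the mass. By the Paley--Zygmund and Markov inequalities, with positive probability there are infinitely many integers $R$ for which the mass is at least $1/4$ and the energy is at most $C$.

A subsequential weak limit is then a non-zero measure of finite energy. It is supported by
\[
\mathcal K=\bigcap_R\overline{\{t\in[0,1]:\ \omega(t)\in E_R\}} .
\]
By Frostman's criterion, $\dim\mathcal K\ge\gamma$. This remains true after removing the countably many times at which some point jumps.

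At any remaining time $t\in\mathcal K$, the configuration is locally continuous in time. So $\omega(t)$ belongs to all the $G_k$, and it is non-degenerate. On a given bounded set, the tilings at nearby times are therefore small isotopic deformations of the tiling at time $t$. Some of these times satisfy $\arm_j(1,R+1)$. Hence $\omega(t)\in\arm_j(2,R)$.
\end{proof}

\section{Absence of noise sensitivity for $t_n$ sufficiently small}

In this appendix, we prove Theorem \ref{t.NS} ii). Let $h$ be a test function with domain $U$. Let $\square$ be a unit square whose center $x_0$ satisfies $B(x_0,d)\subseteq U$, and let $|v|\le1$. We first show that
\begin{equation}\label{e.move}
\int_\square\Pro\big[h(\omega+x)\ne h(\omega+x+v)\big]\,dx\le C|v|\,\alpha_4(d)+Ce^{-cd^2},
\end{equation}
where $\omega+x+v$ is $\omega$ with a point added at $x+v$.

Let $b$ be the smallest element of $\{2,4,8,\dots\}$ such that $\Sh(x_0,b)$ holds. The probability that $5b\ge d$ is at most $Ce^{-cd^2}$. If $5b<d$, then by Lemma \ref{l.top} a change of $h$ requires two things. First, $\harm_4(x_0;5b,d)$ holds. Second, $[x,x+v]$ meets one of at most $2|\omega\cap B(x_0,4b)|$ Delaunay circles. For a given circle, the corresponding $x\in\square$ form a set of area at most $C|v|$. By independence, the total contribution is at most
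\[
C|v|\sum_bb^2e^{-cb^2}\alpha_4(5b,d)\le C|v|\,\alpha_4(d).
\]
This proves \eqref{e.move}.

Now fix $\gamma>0$. Let $V=[-\gamma n/2,(1+\gamma/2)n]^2$ and $F=\E[g_n^\gamma\mid\omega\cap V]$. Since $g_n$ is determined by $\omega\cap V$ with probability $1-o(1)$, we have $\|F-g_n\|\le\|g_n^\gamma-g_n\|+o(1)$.

Give the points independent uniform labels in $[0,1]$, and move them to their positions at time $t$ in the order of their labels. At each value of the label, the configuration has law $\Pro$. Only finitely many moves affect $F$. The triangle inequality and the Mecke formula thus give
\[
\E\big|F(\omega(0))-F(\omega(t))\big|\le\int_{\R^2}\E\big|F(\omega+x)-F(\omega+x+X_t)\big|\,dx .
\]
Condition on $X_t=v$. Only the $x$ such that $x\in V$ or $x+v\in V$ contribute. By Lemma \ref{l.piv}, the integrand is always at most $C\alpha_4(\gamma n)$. If $|v|>1$, the integral is therefore at most $C_\gamma N(n)$.

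If $|v|\le1$, the $x$ such that exactly one of $x,x+v$ belongs to $V$ form a set of area at most $Cn|v|$. For the others we use \eqref{e.move} with $h=g_n^\gamma$ and $d=\gamma n/4$. The integral is then at most $C_\gamma|v|N(n)+o(1)$. Altogether,
\[
\Pro\big[g_n(\omega(0))\ne g_n(\omega(t_n))\big]\le2\|g_n^\gamma-g_n\|+C_\gamma\,\eps(t_n)N(n)+o(1).
\]
We let $n\to\infty$, then $\gamma\to0$, and apply Lemma \ref{l.cont}.\qed

\end{document}
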